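\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exe}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tu}{\bigtriangleup}
\newcommand{\bs}{\backslash}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TI}{$\mathrm{T}_{\mathrm{ind}}$}

\begin{document}
\title[Irreducible lattices and Properties FM and FW]{Irreducible lattices, induced representations, and Properties FM and FW}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two conjectures of Cornulier: irreducible lattices in connected semisimple Lie groups with at least two simple factors and no compact factor have Properties FM and FW. Both come from a uniform spectral gap for the representations induced from tracial representations of arbitrary subgroups. This gap also yields Property $\tau$ with respect to all finite index subgroups, and character rigidity.
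\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basic definitions}

Let $\Gamma$ be a countable group acting on a set $X$. One calls $M\subset X$ {\em commensurated} if $M\tu\gamma M$ is finite for each $\gamma\in\Gamma$, and {\em transfixed} if $M$ differs from some invariant subset by a finite set. We are concerned with three weakenings of Kazhdan's Property T, studied by Cornulier in \cite{Cor13,Cor15}.

\begin{defn}
The group $\Gamma$ has
\begin{itemize}
\item {\em Property FW} if commensurated subsets of $\Gamma$-sets are always transfixed;
\item {\em Property FM} if each $\Gamma$-set carrying an invariant mean has a finite orbit;
\item {\em Property dFH} if $H^1(\Gamma,\ell^2(X))=0$ for all $\Gamma$-sets $X$.
\end{itemize}
\end{defn}

Property FW amounts to the existence of a fixed point in each action on a CAT(0) cube complex, with no restriction on the dimension. Property dFH implies Properties FW, FM and $\tau$ \cite[Proposition 6.5]{Cor15}. Throughout, Property $\tau$ refers to {\em all} finite index subgroups.

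\begin{defn}[\cite{Cor15}]
A locally compact group $G=G_1\dots G_n$ is {\em semisimple of algebraic type} if it is an almost direct product of the $G_i$ (a quotient of $\prod G_i$ by a finite subgroup), where $G_i$ is the group of $\mathbf{K}_i$-points of a connected, almost $\mathbf{K}_i$-simple, $\mathbf{K}_i$-isotropic group over a local field $\mathbf{K}_i$. A lattice $\Gamma$ in such a group, or in a connected semisimple Lie group with simple factors $G_i$, is {\em irreducible} if $G_i\Gamma$ is dense for each $i$.
\end{defn}

\subsection{Irreducible lattices}

Our first result settles Conjectures 1.9 and 1.10 of \cite{Cor15}.

\begin{thm}[see \S\ref{s_fw}]\label{ilie}
Let $G$ be a connected semisimple Lie group with no compact factor and at least two simple factors; its center may be infinite. Then every irreducible lattice in $G$ has Property dFH, and hence Properties FW and FM.
\end{thm}

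Cornulier proved this when some simple factor has Property T \cite[Theorems 1.12 and 6.14]{Cor15}; for Property FM, that case is also due to Bekka and Olivier \cite{BO}. In the absence of such a factor, Property FW was known for some non-cocompact lattices, by bounded generation \cite{Cor13}. There were also results for restricted classes of actions on cube complexes: finite-dimensional complexes \cite{CFI}, actions with solvable hyperplane stabilizers \cite{Zha}, and actions with a contracting isometry \cite{CM}.

The Property T hypothesis can be removed over other local fields as well.

\begin{thm}[see \S\ref{s_fw}]\label{ialg}
Let $\Gamma$ be an irreducible lattice in a group $G=G_1\dots G_n$ that is semisimple of algebraic type, with $n\ge 2$. Assume that no $\mathbf{K}_i$ has characteristic $2$ or $3$, or else that some $G_i$ has Property T. Then
\begin{itemize}
\item $\Gamma$ has Properties FM and $\tau$;
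\item Properties FW and dFH for $\Gamma$ are equivalent, and they hold exactly when no $G_i$ is non-Archimedean of rank $1$.
\end{itemize}
\end{thm}

\begin{exe}
The groups $\SL_2(\mathbf{Z}[\sqrt2])$ and $\SL_2(\mathbf{Z}[1/p])$ have Property FM; for the first one this answers a question of Glasner and Monod \cite[4.I]{GM}. Cocompact irreducible lattices in $\SL_2(\mathbf{R})^2$ have Properties FW, FM and $\tau$.
\end{exe}

\subsection{A uniform spectral gap}

Both theorems are deduced from a statement about a much larger class of representations.

\begin{defn}
Let $N$ be a von Neumann algebra with a faithful normal tracial state, with $L^2(N)$ separable. A homomorphism from a group $\Lambda$ to the unitary group of $N$ defines a representation of $\Lambda$ on $L^2(N)$ by left multiplication; we call such representations {\em tracial}.

A unitary representation of a countable group $\Gamma$ is {\em tracially induced} if it is contained in a direct sum of representations $\Ind_\Lambda^\Gamma\sigma$, where the $\Lambda$ are arbitrary subgroups and the $\sigma$ are tracial. We say that $\Gamma$ has {\em Property \TI} if every tracially induced representation with almost invariant vectors has a nonzero invariant vector.
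\end{defn}

The representations $\ell^2(X)$ are tracially induced (take $N=\mathbf{C}$), and so are the finite-dimensional ones (take $\Lambda=\Gamma$ and $N$ a matrix algebra).

\begin{thm}[see \S\ref{s_main}]\label{imain}
The lattices of Theorems \ref{ilie} and \ref{ialg} have Property \TI.
\end{thm}

\begin{cor}[see \S\ref{s_exp}]\label{iexp}
Let $\Gamma$ be one of these lattices and $Q$ a finite generating subset. There exists $\eps>0$ such that
\begin{enumerate}
\item for every transitive $\Gamma$-set $X$, finite or not, and every finite $F\subset X$ with $\#F\le\frac12\#X$, we have $\max_{s\in Q}\#(F\tu sF)\ge\eps\,\#F$;
\item\label{tfd} for every finite-dimensional unitary representation $\pi$ without nonzero invariant vectors, we have $\max_{s\in Q}\|\pi(s)\xi-\xi\|\ge\eps\|\xi\|$ for all $\xi$.
\end{enumerate}
\end{cor}

Assertion (\ref{tfd}) is Property (T;FD) of Lubotzky and Zimmer \cite{LZ}. The congruence subgroup property, which is unknown for many of these lattices, is not used.

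\subsection{Characters}

A {\em character} of $\Gamma$ is a normalized, conjugation-invariant, positive definite function. Combining Theorem \ref{imain} with the charmenability theorem of Bader, Boutonnet, Houdayer and Peterson \cite{BBHP}, we get:

\begin{cor}[see \S\ref{s_char}]\label{ichar}
Let $\Gamma$ be as in Theorem \ref{ilie}, with $G$ center-free. Then every extremal character of $\Gamma$ is either $\delta_1$ or the normalized trace of a finite-dimensional unitary representation.
\end{cor}

This is the character rigidity conjecture of Connes for these lattices. It was known in the presence of a Property T factor \cite{BBHP}, and for non-cocompact lattices by Dogon, Glasner, Gorfine, Hanany and Levit \cite{DGGHL}. Dogon and Vigdorovich \cite{DV} related the general case to a robust form of Property (T;FD). The weaker statement that ergodic probability-preserving actions of $\Gamma$ are essentially free or finite was recently proved by Machado and Yifrach \cite{MY}.

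\subsection{Method and limitations}

Suppose that $G=G_1\times G_2$, that $\Gamma$ is a cocompact congruence lattice, and that $\Lambda\subset\Gamma$ has finite index. Let $T$ be an averaging operator on $G_2$, acting on $L^2_0(\Lambda\bs G)$. Its eigenspaces are $G_1$-invariant. So each eigenvalue has multiplicity at least a power of $1/\delta$ among the functions that are smooth at scale $\delta$ along $G_1$. On the other hand, kernels on $\Lambda\bs G$ are dominated by kernels on $\Gamma\bs G$, where a spectral gap is known, and this forbids large multiplicities for eigenvalues close to $1$. The index of $\Lambda$ only enters through a constant factor, which plays no role as $\delta\to0$.

For arbitrary $\Lambda$, we replace the count of multiplicities by Bessel's inequality at a single point. The outcome is a dichotomy (Theorem \ref{dich}): one of the two factors always has a uniform gap.

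Playing multiplicities against kernel bounds is the method of Sarnak and Xue \cite{SX}. Kelmer and Sarnak \cite{KS} used the trace formula to obtain a gap for each factor, for an individual non-congruence lattice in $\mathrm{PSL}_2(\mathbf{R})^n$. The transfer of information from one factor to the other goes back to Margulis' normal subgroup theorem \cite{Mar}, and was developed in \cite{Sha,BGL,MY}. In particular, Machado and Yifrach also translate a vector along a split torus of one factor while controlling it by the other; their argument relies on an invariant probability measure, which is not available here.

We do not treat lattices in characteristic $2$ or $3$ when all factors have rank $1$. This restriction comes only from the arithmetic input of \S\ref{s_arith}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminaries}

\subsection{Stability of Property \TI}

\begin{lem}\label{stab}
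Property \TI{} passes to quotients, and from a finite index subgroup to the whole group.
\end{lem}
\begin{proof}
Tracially induced representations are stable under pulling back by a surjection, which gives the first assertion. By Mackey's formula they are also stable under restriction to subgroups.

Let $\Gamma'$ have finite index in $\Gamma$ and have Property \TI. Let $(\xi_n)$ be almost invariant unit vectors in a tracially induced representation of $\Gamma$. The orthogonal of the $\Gamma'$-invariant vectors has no almost $\Gamma'$-invariant vectors, so we can suppose that $\xi_n$ is $\Gamma'$-invariant. For large $n$, the finite orbit $\Gamma\xi_n$ lies within distance $1/2$ of $\xi_n$, and its barycenter is a nonzero invariant vector.
\end{proof}

\subsection{Averaging operators}\label{s_av}

On a compactly generated unimodular group, call $\psi$ {\em admissible} if it is a continuous symmetric probability density whose support is a compact generating neighborhood of $1$. For a unitary representation $\pi$, the operator $\pi(\psi)$ is then a self-adjoint contraction, and it has norm $1$ if and only if $\pi$ has almost invariant vectors \cite[\S G.4]{BHV}. Taking direct sums, we see that if the group has Property T, then $\|\pi(\psi)\|$ is bounded away from $1$ as $\pi$ ranges over the representations without nonzero invariant vectors.

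\subsection{Basic groups}\label{s_basic}

We call a group {\em basic} if it is of one of the following two kinds:
\begin{itemize}
\item a connected non-compact Lie group with simple Lie algebra;
\item the group of $\mathbf{K}$-points of a simply connected, almost $\mathbf{K}$-simple, $\mathbf{K}$-isotropic group over a non-Archimedean local field $\mathbf{K}$.
\end{itemize}
Basic groups are non-amenable and have no proper closed subgroup of finite index. Those of rank $\ge2$ have Property T \cite[\S\S1.6, 3.5]{BHV}.

Let $G_1$ be basic of rank $1$, with center $Z$. Let $P$ be a minimal parabolic subgroup and $U$ its unipotent radical. We use the following standard facts (see \cite[Chap.~I]{Mar} for the algebraic case).
\begin{itemize}
\item The normalizer of $U$ is $P$, which is amenable. Any two distinct conjugates of $U$ generate $G_1$.
\item There are an element $a$ of a split torus of $P$ and a compact subset $\Omega\subset G_1$ such that $a^nua^{-n}\to1$ uniformly for $u$ in compact subsets of $U$, and
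\[G_1=\bigcup_{n\ge0}\Omega Za^n\Omega\qquad\text{(Cartan decomposition).}\]
\end{itemize}
In the Lie case, the Lie algebra of $U$ is a sum of root spaces $\mathfrak{g}_\alpha\oplus\mathfrak{g}_{2\alpha}$ for a split Cartan subspace $\mathfrak{a}$ (possibly $\mathfrak{g}_{2\alpha}=0$). We choose $a\in\exp\mathfrak{a}$ so that $\Ad(a)$ is multiplication by $1/2$ on $\mathfrak{g}_\alpha$.

Let $\ell(g)$ be the least $n$ such that $g\in\Omega Za^n\Omega$.

\begin{lem}\label{kappa}
Let $\psi_1$ be admissible on $G_1$. There exists $\kappa<1$ such that $\|\pi(\psi_1)\|\le\kappa$ in each of the following cases:
\begin{enumerate}
\item\label{ka1} $\pi$ is induced from a unitary representation of a conjugate of $P$;
\item\label{ka2} for a dense set of vectors $\xi$, we have $\langle\pi(g)\xi,\xi\rangle=O(2^{-\ell(g)/2})$.
\end{enumerate}
\end{lem}
\begin{proof}
In case (\ref{ka1}), $\pi$ is weakly contained in the regular representation because $P$ is amenable, and we conclude by non-amenability of $G_1$.

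For (\ref{ka2}), let $\bar\psi$ be the image of $\psi_1$ on $G_1/Z$, and $\beta<1$ the norm of convolution by $\bar\psi$ on $L^2(G_1/Z)$. The volume of $\{\ell\le n\}$ in $G_1/Z$ grows at most exponentially, so $2^{-\ell/2}\in L^q(G_1/Z)$ for some $q>2$. By H\"older's inequality and $\|\bar\psi^{*m}\|_1=1$,
\[|\langle\pi(\psi_1)^m\xi,\xi\rangle|\le C_\xi\|\bar\psi^{*m}\|_{q/(q-1)}\le C_\xi\|\bar\psi^{*m}\|_2^{2/q}\le C'_\xi\,\beta^{2m/q}.\]
So the spectral measure of $\xi$ is supported in $[-\beta^{2/q},\beta^{2/q}]$. By density, $\|\pi(\psi_1)\|\le\beta^{2/q}$.
\end{proof}

\subsection{Congruence lattices}\label{s_arith}

On a space of finite measure, $L^2_0$ denotes the orthogonal of the constants.

\begin{thm}[Clozel \cite{Clo}; Mohammadi and Tamam \cite{MT}]\label{clo}
Let $k$ be a global field of characteristic different from $2$ and $3$, with ring of adeles $\mathbf{A}$. Let $\mathbf{H}$ be a simply connected, absolutely almost simple $k$-group, isotropic at a place $v$. Then $\mathbf{H}(k_v)$ has no almost invariant vectors in $L^2_0(\mathbf{H}(k)\bs\mathbf{H}(\mathbf{A}))$.
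\end{thm}

The number field case is \cite{Clo}. The function field case is \cite{MT}, where $\mathbf{H}$ is assumed to have no non-standard isogeny; this is automatic in characteristic $\ge5$.

\begin{cor}\label{ssg}
Let $G=G_1\times\dots\times G_n$ be a product of $n\ge2$ basic groups, none of characteristic $2$ or $3$. Assume that $G$ is connected or has finite center. Then every finitely generated irreducible lattice $\Gamma$ in $G$ is commensurable with a lattice $\Gamma_0$ such that no $G_i$ has almost invariant vectors in $L^2_0(\Gamma_0\bs G)$.
\end{cor}
\begin{proof}
Let $\bar G$ be the quotient of $G$ by its center $Z(G)$. The group $\Gamma$ has finite index in $\Gamma Z(G)$ (see \cite[Corollary 5.17]{Rag72} in the connected case), so its image $\bar\Gamma$ is an irreducible lattice in $\bar G$.

The arithmeticity theorem (\cite[Chap.~IX]{Mar}, \cite{Ven}) provides $k$ and $\mathbf{H}$ as in Theorem \ref{clo}, a finite set $S$ of places containing the Archimedean ones, and a continuous surjective homomorphism $\prod_{v\in S}\mathbf{H}(k_v)\to\bar G$ with compact kernel, such that the image $\bar\Gamma_0$ of an $S$-congruence subgroup is commensurable with $\bar\Gamma$. Each simple factor of $\bar G$ is the image of one of the isotropic $\mathbf{H}(k_v)$.

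By strong approximation, $L^2_0(\bar\Gamma_0\bs\bar G)$ embeds into $L^2_0(\mathbf{H}(k)\bs\mathbf{H}(\mathbf{A}))$, equivariantly for $\prod_{v\in S}\mathbf{H}(k_v)$. By Theorem \ref{clo}, we can take for $\Gamma_0$ the inverse image of $\bar\Gamma_0$ in $G$.
\end{proof}

\section{Translates of smooth vectors in rank 1}

Let $G_1$ be basic of rank $1$, with the notation of \S\ref{s_basic}. Let $(\pi,\HH)$ be a unitary representation of $G_1$ and $V$ a Hilbert space. We call a bounded operator $L:V\to\HH$ {\em smooth} if
\begin{itemize}
\item in the Lie case, $\|\pi(\exp W)L-L\|=O(\|W\|)$ for $W$ in the Lie algebra;
\item in the non-Archimedean case, $\pi(h)L=L$ for all $h$ in some open subgroup.
\end{itemize}
Smooth operators form a vector space, stable under $L\mapsto\pi(g)L$. If $\varphi$ is a compactly supported smooth (resp.\ locally constant) function on $G_1$, then $\pi(\varphi)L$ is smooth for every bounded $L$. For Properties FM, FW and $\tau$, only the case $V=\mathbf{C}$ is needed, in which $L$ is just a vector.

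\subsection{Small neighborhoods}

\begin{lem}\label{small}
There are $b\ge2$, $c>0$ and a decreasing sequence $(B_n)_{n\ge0}$ of compact neighborhoods of $1$, all depending only on $G_1$, with $\vol(B_n)\ge cb^{-n}$ and the following property. For every smooth $L$ and compact $U_0\subset U$, there is $C$ such that
\[\|\pi(hg)L-\pi(g)L\|\le C2^{-n},\qquad\forall n\ge0,\ h\in B_n,\ g\in U_0Za^n.\]
\end{lem}
\begin{proof}
The left-hand term equals $\|\pi(g^{-1}hg)L-L\|$. In the Lie case we have $\|\Ad(g^{-1})\|=O(4^n)$. So we can take $B_n=\{\exp W:\|W\|\le8^{-n}\}$ and $b=8^{\dim G_1}$.

In the non-Archimedean case, embed $G_1$ in some $\mathrm{GL}_d(\mathbf{K})$, and let $\varpi$ be a uniformizer. Choose $s\ge1$ with $|\varpi|^s\|a\|\|a^{-1}\|<1$, and let $B_n$ be the group of $h\in G_1$ with $\|h-1\|\le|\varpi|^{sn+1}$. The index $[B_0:B_n]$ grows at most exponentially. Moreover $g^{-1}hg$ tends to $1$ uniformly as $n\to\infty$, so it fixes $L$ for large $n$.
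\end{proof}

\subsection{Almost orthogonality}

The next lemma is a quantitative form of the Mautner phenomenon. The point is that the rate does not depend on $\pi$, however close $\pi$ is to the trivial representation.

\begin{lem}\label{bessel}
There is a generating subset $\Sigma$ of $U$ with the following property. Let $u_0\in\Sigma$, let $L$ be smooth, and put $L'=\pi(u_0)L-L$. Then there are a compact $U_0\subset U$, a constant $C$, and subsets $F_n\subset U$ with $\#F_n=2^n$ and $a^nF_na^{-n}\subset U_0$, such that
\[\sum_{u\in F_n}\|L'^*\pi(u)^*\eta\|^2\le Cn\|\eta\|^2,\qquad\forall n\ge1,\ \eta\in\HH.\]
\end{lem}
\begin{proof}
The left-hand term is $\|J^*\eta\|^2$, where $J:V^{F_n}\to\HH$ maps $(v_u)$ to $\sum\pi(u)L'v_u$. The matrix of $J^*J$ has entries $L'^*\pi(u^{-1}u')L'$. By Schur's test, it is enough to show that
\begin{equation}\label{rows}
\sum_{u'\in F_n}\|L'^*\pi(u^{-1}u')L'\|\le Cn,\qquad\forall u\in F_n.
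\end{equation}

{\em Lie case.} Let $\Sigma$ consist of the $\exp X$ with $X$ nonzero in $\mathfrak{g}_\alpha$ or in $\mathfrak{g}_{2\alpha}$. For $u_0=\exp X$, write $u(t)=\exp tX$, and take $F_n=\{u(j):1\le j\le2^n\}$ and $U_0=u([0,1])$. Choose $A\in\mathfrak{a}$ with $[A,X]=X$. For $|j|\ge2$, the element $s=\exp(\log(1+1/j)A)$ satisfies $su(j)s^{-1}=u(j+1)$. Hence
\[L'^*\pi(u(j))L'=\big(\pi(s^{-1})L'\big)^*\,\pi(u(j))\,\pi(s^{-1})L-L'^*\pi(u(j))L.\]
As $L$ and $L'$ are smooth, this has norm $O(1/|j|)$. Summing the harmonic series gives (\ref{rows}).

{\em Non-Archimedean case.} Take $\Sigma=U$. Let $U_0$ be a compact open subgroup of $U$ with $aU_0a^{-1}\subsetneq U_0$, for instance $\bigcap_{n\ge0}a^{-n}U_1a^n$ for any compact open subgroup $U_1$. Let $F_n$ consist of $2^n$ elements of $a^{-n}U_0a^n$ lying in distinct left cosets of $U_0$. We claim that $L'^*\pi(u)L'=0$ for all $u\in U$ outside a compact subset. Then the sum in (\ref{rows}) has a bounded number of nonzero terms, and we are done.

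Let $K$ be a compact open subgroup of $G_1$ fixing $L$ and $L'$. Let $o$ be a vertex of the Bruhat--Tits tree and $\omega$ the end fixed by $P$, so that $a^{-n}o\to\omega$. Write $u=ca^nc'$ with $c\in\Omega Z$ and $c'\in\Omega$; here $Z$ is finite. Let $u$ tend to infinity in $U$. Then $n\to\infty$, and $u^{-1}o\to\omega$ because $u^{-1}o$ stays on a horosphere centered at $\omega$. Since $u^{-1}o$ is at bounded distance from $c'^{-1}a^{-n}o$, it follows that $c'^{-1}\omega\to\omega$.

The orbit $K\omega$ is open in the space of ends. So for large $u$ there is $k\in K$ such that $p=c'k$ belongs to $P$. As $p$ stays bounded and normalizes $U$, the element
\[k'=(uk)u_0(uk)^{-1}=ca^n(pu_0p^{-1})a^{-n}c^{-1}\]
tends to $1$, and eventually belongs to $K$. Then
\[L'^*\pi(u)L'=L'^*\pi(uk)L'=L'^*(\pi(k')-1)\pi(uk)L=0.\qedhere\]
\end{proof}

\section{A dichotomy for induced representations}

\subsection{Setting}\label{s_set}

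Let $G=G_1\times G'$, where $G_1$ is basic of rank $1$ and $G'$ is a second countable, compactly generated, unimodular group. Fix admissible functions $\psi_1$ on $G_1$ and $\psi'$ on $G'$. We denote by $R$ the action of $G$ by right translations on any space of functions, and put $T=R(\psi')$.

Let $\Gamma$ be a lattice in $G$. We assume that, for some $0<r<1$,
\begin{equation}\label{gap}
\|T\|\le r\quad\text{on }L^2_0(\Gamma\bs G).
\end{equation}
With $b$ as in Lemma \ref{small}, define $\theta>0$ by $b^\theta=2^{1/3}$, and put $\rho=r^\theta<1$. Let $\kappa$ be given by Lemma \ref{kappa}.

Let $\Lambda$ be any subgroup of $\Gamma$, and $\sigma$ a tracial representation of $\Lambda$ on $V=L^2(N)$. The space $\HH$ of $\Ind_\Lambda^G\sigma$ consists of the $f:G\to V$ such that $f(\lambda x)=\sigma(\lambda)f(x)$ for $\lambda\in\Lambda$, and $\int_{\Lambda\bs G}\|f(x)\|^2dx<\infty$. Let $\HH_1\subset\HH$ be the orthogonal of the $G_1$-invariant vectors.

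\begin{thm}\label{dich}
At least one of the following holds:
\begin{enumerate}
\item\label{d1} $\|T\|\le\rho$ on $\HH_1$;
\item\label{d2} $\|R(\psi_1)\|\le\kappa$ on $L^2(\Lambda\bs G)$, and therefore on $\HH$.
\end{enumerate}
\end{thm}

Note that $\rho$ and $\kappa$ depend neither on $\Lambda$ nor on $\sigma$. The constants $C$ below are allowed to depend on them.

The algebra $N$ acts on the right on $V$, hence on $\HH$, and this action commutes with $G$. We call an operator {\em $N$-linear} if it commutes with these right actions. An $N$-linear bounded operator $A$ on $V$ is left multiplication by an element of $N$. By traciality, it satisfies
\begin{equation}\label{trace}
\|A(1)\|=\|A^*(1)\|.
\end{equation}
This is the only use of the trace.

Let $E\subset\HH_1$ be the spectral subspace of $T$ corresponding to $\{t:|t|\ge\rho\}$. It is $G_1$-invariant, the orthogonal projection $p_E$ onto it is $N$-linear, and $T$ is invertible on $E$ with $\|T^{-1}\|\le\rho^{-1}$. If $f\in E$ and $\varphi$ is a bounded compactly supported function on $G_1$, then $R(\varphi)f=R(\varphi\otimes\psi')T^{-1}f$ is a continuous function on $G$.

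\subsection{A pointwise bound}

Let $\varphi_n=\mathbf{1}_{B_n}/\vol(B_n)$, so that $\|\varphi_n\|_2=O(b^{n/2})$.

\begin{lem}\label{point}
For every compact $D\subset G$ there is $C$ such that
\[\|(R(\varphi_n)f)(x)\|\le C2^{n/6}\|f\|,\qquad\forall n\ge1,\ x\in D,\ f\in E.\]
\end{lem}
\begin{proof}
For $m\ge1$, put $\Phi_m=\varphi_n\otimes\psi'^{*m}$. For $\Delta=\Lambda$ or $\Gamma$, consider the non-negative function on $\Delta\bs G$ given by
\[k_m^\Delta(y)=\sum_{\gamma\in\Delta}\Phi_m(x^{-1}\gamma y).\]
For $h\in\HH$, we have
\[\|(R(\Phi_m)h)(x)\|\le\int_G\Phi_m(x^{-1}y)\|h(y)\|\,dy\le\|k_m^\Lambda\|_{L^2(\Lambda\bs G)}\|h\|.\]
The function $k_m^\Gamma$ is obtained by summing $k_m^\Lambda$ over the fibers of $\Lambda\bs G\to\Gamma\bs G$. By non-negativity,
\[\|k_m^\Lambda\|_{L^2(\Lambda\bs G)}\le\|k_m^\Gamma\|_{L^2(\Gamma\bs G)}.\]

Since $\psi'$ is symmetric, $k_m^\Gamma=T^{m-1}k_1^\Gamma$. The function $k_1^\Gamma$ has integral $1$. The number of nonzero terms in the sum defining it is bounded independently of $n$, $y$ and $x\in D$, so its $L^2$-norm is $O(b^{n/2})$. Separating the constant part and using (\ref{gap}), we get $\|k_m^\Gamma\|_2\le C(1+r^mb^{n/2})$. Applying this to $h=T^{-m}f$ yields
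\[\|(R(\varphi_n)f)(x)\|\le C(1+r^mb^{n/2})\rho^{-m}\|f\|.\]
Choose the least $m$ with $r^m\le b^{-n/2}$. Then $\rho^{-m}\le\rho^{-1}b^{\theta n/2}=\rho^{-1}2^{n/6}$.
\end{proof}

\subsection{Escape of mass}

\begin{lem}\label{escape}
Let $L:V\to E$ be smooth and $N$-linear, let $u_0\in\Sigma$, and put $f'=(R(u_0)-1)L(1)$. For every compact $D\subset G$ there is $C$ such that
\[\int_D\|f'(xza^n)\|^2dx\le C2^{-n/2},\qquad\forall n\ge0,\ z\in Z.\]
\end{lem}
\begin{proof}
Restriction to a compact subset $D$ is a bounded operator $\HH\to L^2(D,V)$; in particular we can suppose $n\ge1$. Let $L'$, $U_0$ and $F_n$ be as in Lemma \ref{bessel}, and put $D_1=DU_0^{-1}$. For $u\in F_n$, define
\[f_u=R(za^nu)f'=R(za^nu)L'(1)\in E.\]

Fix $x\in D_1$, and define $e_x:\HH\to V$ by $e_x(f)=(R(\varphi_n)p_Ef)(x)$. This operator is $N$-linear, and has norm $O(2^{n/6})$ by Lemma \ref{point}. Put $\eta=R(za^n)^*e_x^*(1)$. Applying (\ref{trace}) to the operators $e_xR(za^nu)L'$, and then Lemma \ref{bessel}, we obtain
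\begin{equation}\label{upper}
\sum_{u\in F_n}\|(R(\varphi_n)f_u)(x)\|^2=\sum_{u\in F_n}\|L'^*R(u)^*\eta\|^2\le Cn2^{n/3}.
\end{equation}

We have $za^nu=v_uza^n$, where $v_u=a^nua^{-n}\in U_0$. So Lemma \ref{small} gives $\|R(\varphi_n)f_u-f_u\|=O(2^{-n})$ in $\HH$. Integrating (\ref{upper}) over $D_1$, we deduce
\[\sum_{u\in F_n}\int_{D_1}\|f_u(x)\|^2dx\le C\big(n2^{n/3}+2^n4^{-n}\big)\le C'2^{n/2}.\]
Finally, $f_u(x)=f'(xv_uza^n)$ and $D_1v_u\supset D$. Hence each of the $2^n$ terms on the left is at least $\int_D\|f'(xza^n)\|^2dx$.
\end{proof}

\subsection{Proof of Theorem \ref{dich}}

The bound on $\HH$ in (\ref{d2}) follows from the bound on $L^2(\Lambda\bs G)$, by the triangle inequality in $V$. Suppose that (\ref{d1}) fails, so that $E\neq0$.

A Borel fundamental domain for $\Lambda$ identifies $\HH$ with $L^2(\Lambda\bs G)\otimes V$ as a right $N$-module. So there is a bounded $N$-linear $L_0:V\to\HH$ with $p_EL_0\neq0$. For a suitable smooth compactly supported $\varphi$ on $G_1$, the operator $L=R(\varphi)p_EL_0$ is nonzero, smooth and $N$-linear. Then $f=L(1)$ is a nonzero continuous function in $E$.

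Consider the subgroup
\[S=\{s\in G_1:\ f(sx)=f(x)\ \ \forall x\in G\}.\]
It is normalized by $\Lambda$, since $f(\lambda x)=\sigma(\lambda)f(x)$. We have $S\neq G_1$: otherwise, $G_1$ being normal in $G$, the function $f$ would be $R(G_1)$-invariant, whereas $f\in\HH_1$. Hence $S$ contains at most one conjugate of $U$.

Suppose that it contains exactly one. Then $\Lambda$ normalizes this conjugate, so $\Lambda\subset P'\times G'$ for some conjugate $P'$ of $P$. As a representation of $G_1$, the space $L^2(\Lambda\bs G)$ is then induced from $P'$, and (\ref{d2}) follows from Lemma \ref{kappa}(\ref{ka1}).

Now suppose that $S$ contains no conjugate of $U$. For every $x_0\in G$, there is $u_0\in\Sigma$ with $x_0u_0x_0^{-1}\notin S$. So there is $g=g_1g'\in G$ such that the continuous function
\[w(x)=f(xu_0g)-f(xg)\]
does not vanish at $x_0$. We have $w(x)=f'(xg')$, where $f'=(R(u_0)-1)R(g_1)L(1)$. Lemma \ref{escape}, applied to $R(g_1)L$ and $Dg'$, shows that
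\[\int_D\|w(xza^n)\|^2dx=O(2^{-n/2})\]
for every compact $D$, uniformly in $z\in Z$.

By compactness, there are finitely many such functions $w_i$ such that $\sum\|w_i\|^2$ is bounded below on $D$ by a positive constant. This sum is left $\Lambda$-invariant, so the same lower bound holds on $\Lambda D$. Therefore, for every compact $D\subset G$,
\[\vol\{x\in D:\ xza^n\in\Lambda D\}=O(2^{-n/2}).\]
Applying this to $D\Omega\cup D\Omega^{-1}$ and using the Cartan decomposition, we obtain
\[\vol\{x\in D:\ xg\in\Lambda D\}=O(2^{-\ell(g)/2}),\qquad g\in G_1.\]
Thus $\langle R(g)\xi,\xi\rangle=O(2^{-\ell(g)/2})$ for every $\xi\in C_c(\Lambda\bs G)$, and (\ref{d2}) follows from Lemma \ref{kappa}(\ref{ka2}).\qed

\section{Property \TI{} for lattices}\label{s_main}

The following criterion holds in every characteristic.

\begin{prop}\label{crit}
Let $\Gamma_0$ be a lattice in a product $G=G_1\times\dots\times G_n$ of basic groups. Assume that, whenever $G_i$ does not have Property T, there is $j\neq i$ such that $G_j$ has no almost invariant vectors in $L^2_0(\Gamma_0\bs G)$. Then every finite index subgroup of $\Gamma_0$ has Property \TI.
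\end{prop}
\begin{proof}
Choose admissible functions $\psi_i$ on $G_i$, and put $\psi=\bigotimes\psi_i$. Let $\HH$ be the space of $\Ind_\Lambda^G\sigma$, with $\Lambda\subset\Gamma_0$ and $\sigma$ tracial. Let $p_i$ be the projection onto the $G_i$-invariant vectors. We claim that $\|R(\psi)\|\le c_i$ on $(1-p_i)\HH$, for some $c_i<1$ independent of $\Lambda$ and $\sigma$.

If $G_i$ has Property T, this follows from \S\ref{s_av}. Otherwise $G_i$ has rank $1$, and we are in the setting of \S\ref{s_set}, with $G_i$ as first factor, $G'=\prod_{j\neq i}G_j$ and $\psi'=\bigotimes_{j\neq i}\psi_j$; condition (\ref{gap}) holds by assumption. Since $R(\psi)=R(\psi_i)T$, Theorem \ref{dich} gives the claim with $c_i=\max(\rho,\kappa)$.

The $p_i$ commute with each other and with $G$. The orthogonal of the $G$-invariant vectors is therefore the orthogonal sum of the $G$-invariant subspaces $p_1\cdots p_{i-1}(1-p_i)\HH$. So on this orthogonal we have $\|R(\psi)\|\le\max c_i<1$. This bound passes to direct sums and to subrepresentations.

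Let $\Gamma'$ have finite index in $\Gamma_0$, and let $\pi$ be a tracially induced representation of $\Gamma'$ with almost invariant vectors. As $\Gamma'$ is a lattice, $\Ind_{\Gamma'}^G\pi$ has almost invariant vectors. By induction in stages, the above bound applies to it, so it has nonzero $G$-invariant vectors. Hence $\pi$ has nonzero invariant vectors (see \cite[\S1.7]{BHV} for these two standard steps).
\end{proof}

\begin{proof}[Proof of Theorem \ref{imain}]
The lattice $\Gamma$ is finitely generated (\cite[\S IX.3]{Mar}, \cite{Rag89}). We first pass to a product $\tilde G=\prod\tilde G_i$ of basic groups.

In the setting of Theorem \ref{ilie}, let $\tilde G$ be the universal covering of $G$. In the setting of Theorem \ref{ialg}, let $\tilde G_i$ be the group of $\mathbf{K}_i$-points of the simply connected covering of the $i$th factor. Then $\tilde G\to G$ has finite kernel, its image $G^+$ is closed and normal, and $G/G^+$ is compact abelian of finite exponent \cite[\S I.2.3]{Mar}. So $\Gamma\cap G^+$ has finite index in $\Gamma$.

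In both cases, the inverse image $\tilde\Gamma$ of $\Gamma$ is a finitely generated lattice in $\tilde G$, and it maps onto a finite index subgroup of $\Gamma$. The closure of its projection to $\tilde G/\tilde G_i$ has finite index, hence is the whole group; so $\tilde\Gamma$ is irreducible. By Lemma \ref{stab}, it is enough to find a finite index subgroup of $\tilde\Gamma$ with Property \TI.

If no factor has characteristic $2$ or $3$, let $\Gamma_0$ be given by Corollary \ref{ssg}. By Proposition \ref{crit}, the group $\tilde\Gamma\cap\Gamma_0$ has Property \TI.

Otherwise, some $G_j$ has Property T by assumption, and so does $\tilde G_j$. By irreducibility, $\tilde G_j$ has no nonzero invariant vectors in $L^2_0(\tilde\Gamma\bs\tilde G)$, hence no almost invariant vectors. So Proposition \ref{crit} applies to $\Gamma_0=\tilde\Gamma$.
\end{proof}

\begin{rem}
A lattice in $\SL_2(\mathbf{R})^2$ does not have Property T, so some restriction on the representations is needed. For an arbitrary unitary $\sigma$, Lemma \ref{point} remains true, and what breaks down is the equality in (\ref{upper}).
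\end{rem}

\section{Applications}

\subsection{Invariant means and expansion}\label{s_exp}

\begin{prop}\label{fm}
A countable group with Property \TI{} has Properties FM and $\tau$.
\end{prop}
\begin{proof}
If $X$ has an invariant mean, then $\ell^2(X)$ has almost invariant vectors \cite[Lemma 5.9]{Cor15}. So it has a nonzero invariant vector, and $X$ has a finite orbit. For Property $\tau$, apply the definition to the direct sum of the $\ell^2_0(\Gamma/\Lambda)$, where $\Lambda$ ranges over the finite index subgroups.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iexp}]
Tracially induced representations are stable under direct sums and subrepresentations. So there is $\eps>0$ such that, for every such representation $\pi$ and every vector $\xi$,
\[\max_{s\in Q}\|\pi(s)\xi-\xi\|\ge\eps\, d(\xi,\HH_\pi^\Gamma).\]
This contains the second assertion. For the first, take $\xi=\mathbf{1}_F\in\ell^2(X)$, whose squared distance to the invariant vectors is at least $\frac12\#F$, and replace $\eps$ by $\eps^2/2$.
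\end{proof}

\subsection{Properties dFH and FW}\label{s_fw}

We write $\overline{H^1}$ for reduced cohomology. The following consequence of Shalom's superrigidity theorem \cite{Sha} is obtained in \cite[Example 6.8(4), Propositions 6.10 and 6.13]{Cor15}.

\begin{thm}[Cornulier]\label{red}
Let $G=G_1\dots G_n$ be semisimple of algebraic type, with $n\ge2$ and no non-Archimedean factor of rank $1$. If $\Gamma$ is an irreducible lattice in $G$, then $\overline{H^1}(\Gamma,\ell^2(X))=0$ for every $\Gamma$-set $X$.
\end{thm}

\begin{lem}\label{cent}
Let $\Gamma$ be a countable group with Property \TI.
\begin{enumerate}
\item\label{c1} For every $\Gamma$-set $X$, we have $H^1(\Gamma,\ell^2(X))=\overline{H^1}(\Gamma,\ell^2(X))$.
\item\label{c2} If $Z$ is a central subgroup and $\Gamma/Z$ has Property dFH, then so does $\Gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
The orthogonal of the invariant vectors in $\ell^2(X)$ has no almost invariant vectors. So (\ref{c1}) is Guichardet's lemma \cite[Proposition 2.12.2]{BHV}.

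For (\ref{c2}), write the representation $\pi$ on $\ell^2(X)$ as an orthogonal sum $\HH^0\oplus\HH^1\oplus\HH^2$, where $\HH^0$ consists of the $\Gamma$-invariant vectors and $\HH^0\oplus\HH^1$ of the $Z$-invariant vectors. We can treat separately a cocycle $\beta$ with values in each summand. It satisfies
\begin{equation}\label{coc}
(\pi(z)-1)\beta(\gamma)=(\pi(\gamma)-1)\beta(z),\qquad z\in Z,\ \gamma\in\Gamma.
\end{equation}

On $\HH^0$, the cocycle is a homomorphism. It is zero, because a nonzero homomorphism $\chi:\Gamma\to\mathbf{R}$ would give nontrivial one-dimensional representations $e^{it\chi}$ tending to $1$.

On $\HH^1$, (\ref{coc}) shows that $\beta(z)$ is $\Gamma$-invariant, hence zero. So $\beta$ factors through $\Gamma/Z$. Since $\HH^0\oplus\HH^1\simeq\ell^2(X')$, where $X'$ is the set of finite $Z$-orbits, $\beta$ is a coboundary.

On $\HH^2$, (\ref{coc}) shows that $\beta$ is cohomologous to every convex combination of the $\pi(z)\beta$. By the mean ergodic theorem, some sequence of such combinations tends pointwise to $0$. By (\ref{c1}), $\beta$ is a coboundary.
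\end{proof}

\begin{proof}[Proof of Theorem \ref{ialg}]
The first assertion follows from Theorem \ref{imain} and Proposition \ref{fm}. If no factor is non-Archimedean of rank $1$, then Theorem \ref{red} and Lemma \ref{cent}(\ref{c1}) give Property dFH, and hence Property FW. If some $G_i$ is non-Archimedean of rank $1$, then by irreducibility $\Gamma$ has unbounded orbits on the Bruhat--Tits tree of $G_i$. So it has neither Property FW nor Property dFH.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ilie}]
The image $\bar\Gamma$ of the lattice $\Gamma$ in the adjoint group of $G$ is an irreducible lattice. This adjoint group is finitely covered by the connected group of real points of a simply connected algebraic group. By Theorem \ref{ialg}, the inverse image of $\bar\Gamma$ in this covering has Property dFH, and hence so does its quotient $\bar\Gamma$. Now $\Gamma$ is a central extension of $\bar\Gamma$, and has Property \TI{} by Theorem \ref{imain}. We conclude by Lemma \ref{cent}(\ref{c2}).
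\end{proof}

\subsection{Character rigidity}\label{s_char}

A character with GNS representation $\pi$ is {\em amenable} if $\pi\otimes\bar\pi$ has almost invariant vectors.

\begin{prop}\label{amch}
If $\Gamma$ has Property \TI, then every amenable extremal character of $\Gamma$ is the normalized trace of a finite-dimensional representation.
\end{prop}
\begin{proof}
The algebra $N=\pi(\Gamma)''$ is a finite factor, and $\pi$ acts on $L^2(N)$ by left multiplication. So $\pi\otimes\bar\pi$ is a tracial representation, on $L^2(N\mathbin{\overline{\otimes}}\bar N)$. By Property \TI{} it has a nonzero invariant vector, which means that $\pi$ has a nonzero finite-dimensional subrepresentation. Since $N$ is a factor, it acts faithfully on this subrepresentation, and hence is finite-dimensional.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ichar}]
By the arithmeticity theorem, $\Gamma$ is an arithmetic subgroup of an adjoint simple group over a number field, and it is unbounded at two places at least. For such a group, \cite[Theorem A]{BBHP} shows that every extremal character is either supported on the amenable radical, or generates an amenable von Neumann algebra and is then amenable. The amenable radical of $\Gamma$ is trivial because $G$ is center-free. So the result follows from Theorem \ref{imain} and Proposition \ref{amch}.
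\end{proof}

\begin{thebibliography}{DGGHL}

\bibitem[BBHP]{BBHP} U. Bader, R. Boutonnet, C. Houdayer, J. Peterson. Charmenability of arithmetic groups of product type. Invent. Math. 229 (2022), 929--985.

\bibitem[BGL]{BGL} U. Bader, T. Gelander, A. Levit. Spectral gap for products and a strong normal subgroup theorem. arXiv:2411.07033.

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe, A. Valette. Kazhdan's Property (T). Cambridge Univ. Press, 2008.

\bibitem[BO]{BO} B. Bekka, B. Olivier. On groups with Property $(T_{\ell_p})$. J. Funct. Anal. 267 (2014), 643--659.

\bibitem[CFI]{CFI} I. Chatterji, T. Fern\'os, A. Iozzi. The median class and superrigidity of actions on CAT(0) cube complexes. With an appendix by P.-E. Caprace. J. Topol. 9 (2016), 349--400.

\bibitem[Clo]{Clo} L. Clozel. D\'emonstration de la conjecture $\tau$. Invent. Math. 151 (2003), 297--328.

\bibitem[CM]{CM} I. Chatterji, L. Messaci. Median spaces with the strict separation property and superrigidity of actions. arXiv:2610.27866.

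\bibitem[Cor13]{Cor13} Y. Cornulier. Group actions with commensurated subsets, wallings and cubings. arXiv:1302.5982.

\bibitem[Cor15]{Cor15} Y. Cornulier. Irreducible lattices, invariant means, and commensurating actions. Math. Z. 279 (2015), 1--26. Numbering as in the arXiv version of April 2020.

\bibitem[DGGHL]{DGGHL} A. Dogon, M. Glasner, Y. Gorfine, L. Hanany, A. Levit. Non-uniform higher-rank lattices are character rigid. Preprint, 2025.

\bibitem[DV]{DV} A. Dogon, I. Vigdorovich. Hyperlinearity, stability and asymptotic spectral gap of higher rank lattices. arXiv:2506.20843.

\bibitem[GM]{GM} Y. Glasner, N. Monod. Amenable actions, free products and a fixed point property. Bull. London Math. Soc. 39 (2007), 138--150.

\bibitem[KS]{KS} D. Kelmer, P. Sarnak. Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\mathbf{R})$. J. Eur. Math. Soc. 11 (2009), 283--313.

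\bibitem[LZ]{LZ} A. Lubotzky, R. Zimmer. Variants of Kazhdan's property for subgroups of semisimple groups. Israel J. Math. 66 (1989), 289--299.

\bibitem[Mar]{Mar} G. Margulis. Discrete subgroups of semisimple Lie groups. Springer, 1991.

\bibitem[MT]{MT} A. Mohammadi, N. Tamam. Property $\tau$ in positive characteristic. arXiv:2202.03470.

\bibitem[MY]{MY} S. Machado, Y. Yifrach. Local spectral gap and the Stuck--Zimmer conjecture. arXiv:2609.39424.

\bibitem[Rag72]{Rag72} M. S. Raghunathan. Discrete subgroups of Lie groups. Springer, 1972.

\bibitem[Rag89]{Rag89} M. S. Raghunathan. Discrete subgroups of algebraic groups over local fields of positive characteristics. Proc. Indian Acad. Sci. Math. Sci. 99 (1989), 127--146.

\bibitem[Sha]{Sha} Y. Shalom. Rigidity of commensurators and irreducible lattices. Invent. Math. 141 (2000), 1--54.

\bibitem[SX]{SX} P. Sarnak, X. Xue. Bounds for multiplicities of automorphic representations. Duke Math. J. 64 (1991), 207--227.

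\bibitem[Ven]{Ven} T. N. Venkataramana. On superrigidity and arithmeticity of lattices in semisimple groups over local fields of arbitrary characteristic. Invent. Math. 92 (1988), 255--306.

\bibitem[Zha]{Zha} S. Zhao. On cube and Cremona rigidity for higher-rank lattices. arXiv:2607.07940.

\end{thebibliography}
\end{document}
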